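\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\title{A short proof of the inductive formula for Procesi bundles}
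\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a short proof of two theorems of Losev. The first is an inductive formula for the Bezrukavnikov--Kaledin Procesi bundle. The second says that the normalization of the isospectral Hilbert scheme is Cohen--Macaulay and Gorenstein, and that the normalization morphism is bijective. Our argument also shows that the isospectral Hilbert scheme is normal, so it reproves Haiman's $n!$ theorem. It uses Koszul complexes, Grothendieck duality and classical facts about nested Hilbert schemes. The main step is a vanishing theorem for the Procesi bundle twisted by the $\ell$th tensor power of the dual tautological bundle. A finite difference argument reduces it to the case of at most $\ell$ points, where it holds for dimension reasons.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The $n!$ theorem}
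Let $H_n$ be the Hilbert scheme of ideals $J\subset\C[x,y]$ of codimension $n$. Put $V_n:=(\C^2)^n$, and let $\rho:H_n\to V_n/S_n$ be the Hilbert--Chow morphism. The isospectral Hilbert scheme is
$$IH_n:=(H_n\times_{V_n/S_n}V_n)_{red}.$$
Its points are ideals together with an ordering of their support. The projection $\pi:IH_n\to H_n$ is finite of degree $n!$. The following result is the geometric form of the $n!$ theorem, on which Haiman based his proof of Macdonald positivity.

\begin{Thm}[Haiman, \cite{Haiman}]\label{Thm:Haiman}
The variety $IH_n$ is normal, Cohen--Macaulay and Gorenstein.
\end{Thm}

In particular, $\pi_*\Str_{IH_n}$ is a vector bundle. This is Haiman's Procesi bundle.

\subsection{Inductive construction}
Consecutive Hilbert schemes are linked by the nested Hilbert scheme $H_{n,n-1}$ of pairs $J\subset J'$ with $J\in H_n$, $J'\in H_{n-1}$:
$$H_n\xleftarrow{\ \alpha\ }H_{n,n-1}\xrightarrow{\ \beta\ }H_{n-1}\times\C^2.$$
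Here $\alpha$ remembers $J$, while $\beta$ remembers $J'$ and the support of $J'/J$. Haiman argues by induction along this correspondence. The hard part is to show that the morphism $\hat\alpha$ from $IH_{n,n-1}:=H_{n,n-1}\times_{H_{n-1}}IH_{n-1}$ to $IH_n$ satisfies
\begin{equation}\label{eq:Haiman}
\hat\alpha_*\Str_{IH_{n,n-1}}=\Str_{IH_n},
\end{equation}
where, as everywhere in this paper, the pushforward is derived. For this he needs the polygraph theorem, whose proof is a long explicit construction of bases \cite[Section 4]{Haiman}.

\subsection{Related developments}\label{SS_related}
A {\it normalized Procesi bundle} is a vector bundle $\Q$ on $H_n$ with an isomorphism of $\C[V_n]^{S_n}$-algebras $\C[V_n]\#S_n\xrightarrow{\sim}\End(\Q)$ such that
$$\Ext^i(\Q,\Q)=0\ \text{ for } i>0,\qquad \Q^{S_n}\cong\Str_{H_n}.$$
Bezrukavnikov and Kaledin \cite{BK} constructed such a bundle by quantizing $H_n$ in positive characteristic. The dual of a normalized Procesi bundle is another one, via the anti-involution that fixes $\C[V_n]$ and inverts permutations. Losev \cite{L_Procesi} showed that there are no others, and that for one of the two, $\Q^{S_{n-1}}$ is the tautological bundle $\T_n$. We reprove this in Proposition \ref{Prop:classification}. We write $\Pro_n^{BK}$ for the member of the dual pair with this property. It is the bundle identified with Haiman's in the introduction to \cite{L_ind}. This choice is forced: Theorem \ref{Thm:inductive} fails for the dual bundle already when $n=2$.

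Ginzburg \cite{Ginzburg} used Hodge modules to show that the normalization of $IH_n$ is Cohen--Macaulay and Gorenstein. Losev \cite{L_ind} proved the inductive formula for $\Pro_n^{BK}$ by quantizing $H_{n,n-1}$ and reducing modulo $p$, and deduced that the normalization morphism is bijective. Neither paper obtains the normality of $IH_n$.

One consequence of Haiman's work is that the ideals $\bigcap_{i<j}(x_i-x_j,y_i-y_j)^d$ are free over $\C[y_1,\ldots,y_n]$. Gorsky and Hogancamp \cite{GH} related these ideals to link homology, and Turner \cite{Turner} has recently outlined an independent proof of their freeness. Sempliner and Yang \cite{SY} proved that the closely related commuting scheme is normal and Cohen--Macaulay, using the categorical local Langlands correspondence. Our proofs use none of these results, and of $\Pro_n^{BK}$ they use only the properties listed above.

\subsection{Results and ideas of proof}
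We prove the two main theorems of \cite{L_ind}.

\begin{Thm}\label{Thm:inductive}
For every $n\geqslant1$ there is a $\C[V_n]\#S_{n-1}$-linear isomorphism
$$\alpha_*\beta^*(\Pro^{BK}_{n-1}\boxtimes\Str_{\C^2})\cong\Pro_n^{BK}.$$
\end{Thm}

\begin{Thm}\label{Thm:normalization}
The normalization morphism of $IH_n$ is a bijection, and its source is Cohen--Macaulay and Gorenstein.
\end{Thm}

The same argument gives (\ref{eq:Haiman}) and Theorem \ref{Thm:Haiman}, which contains Theorem \ref{Thm:normalization}.

We take the inductive formula as the definition of objects $\Pro_n\in D^b(\Coh H_n)$:
\begin{equation}\label{eq:def_P}
\Pro_0:=\C,\qquad\Pro_n:=\alpha_*\beta^*(\Pro_{n-1}\boxtimes\Str_{\C^2}).
\end{equation}
Everything will follow from the vanishing
\begin{equation}\label{eq:vanishing}
H^j\big(H_n,\Pro_n\otimes(\T_n^\vee)^{\otimes\ell}\big)=0\qquad\text{for }j\geqslant\ell\geqslant1.
\end{equation}
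Indeed, a point of $H_n$ is cut out by sections of $\T_n$. Tensoring $\Pro_n$ with their Koszul complex, we see from (\ref{eq:vanishing}) that $\Pro_n$ is a globally generated sheaf. It is self-dual up to a twist, hence locally free, and global generation identifies it with $\pi_*\Str_{IH_n}$.

For $n\leqslant\ell$, (\ref{eq:vanishing}) holds because the fibers of $H_{n,n-1}\to V_n/S_n$ have dimension less than $n$. To reach larger $n$ we show that the cohomology behaves like a polynomial of degree $\ell$ in $n$. Let $G(\T_n)$ be a complex built naturally from tensor powers $\T_n^{\otimes i}$ with $i\leqslant\ell$. Then $\beta_*(G(\T_n)^\vee)$ differs from $G(\T_{n-1})^\vee$ by a term $\Delta G(\T_{n-1})^\vee$, where $\Delta G$ is independent of $n$ and involves only powers $i\leqslant\ell-1$. It follows that an upper bound on cohomological degrees that holds for $n\leqslant\ell$ holds for all $n$.

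This proof of (\ref{eq:vanishing}), and its use in place of the polygraph theorem, are to our knowledge new. The induction along $H_{n,n-1}$ and the use of duality are Haiman's. The geometry in Section \ref{SS_nested} is essentially due to Ellingsrud and Str{\o}mme \cite{ES}. Iterating (\ref{eq:def_P}) amounts to pushing forward from the dg flag Hilbert scheme of Gorsky, Negu\c{t} and Rasmussen \cite{GNR}, and a similar complex appears in \cite{Ginzburg}. The Koszul argument is modeled on Castelnuovo--Mumford regularity \cite[Lecture 14]{Mumford}. The operation $\Delta$ is a relative of the Eilenberg--Mac Lane differences of polynomial functors \cite{EM}. Its construction imitates the comparison, by weights, of cohomology on a stable locus and on the ambient stack \cite{Teleman}.

\subsection{Conventions and notation}
We work over $\C$. The functors $f_*$, $f^*$ and the dual $\F^\vee$ are derived, and $\Gamma$ is not. Obvious pullbacks are often omitted. We write $D^{\leqslant m}$ for the class of complexes with no cohomology in degrees greater than $m$. Projective bundles parameterize rank one quotients.

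All dg algebras are graded-commutative, with differential of degree $1$. Linear maps and tensor and symmetric powers obey the Koszul sign rule, and $[d,f]:=d\circ f-(-1)^{\deg f}f\circ d$.

\section{Preliminaries on Hilbert schemes}
\subsection{Classical facts}
The tautological bundle $\T_n$ has fiber $\C[x,y]/J$ at $J$. It carries commuting endomorphisms $X,Y$, the multiplications by $x,y$, and a cyclic section $v$, the class of $1$. We set $\Str(1):=\det\T_n$. The following is all that we quote about Hilbert schemes. See \cite{Fogarty,Fogarty2,Nakajima} for (1), (3), (4) and \cite{Cheah} for (2), which is also due to Tikhomirov.

\begin{Prop}\label{Prop:classical}
The following claims hold.
\begin{enumerate}
\item $H_n$ is smooth and irreducible of dimension $2n$, with trivial canonical bundle. The morphism $\rho$ is projective and $\Str(1)$ is ample.
\item $H_{n,n-1}$ is smooth and irreducible of dimension $2n$.
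\item $\rho$ is an isomorphism over the locus of $n$ distinct points. For $n\geqslant2$ the remaining ideals form an irreducible divisor $E\subset H_n$.
\item Let $z\in V_n/S_n$ consist of one double point and $n-2$ simple points. \'Etale locally at $z$, and up to a smooth factor, $\rho$ is the minimal resolution of $\C^2/\{\pm1\}$ and $IH_n$ is a disjoint union of copies of $\operatorname{Bl}_0\C^2$. So the scheme $\rho^{-1}(z)$ is $\mathbb{P}^1$, and $IH_n$ is smooth at all points over $z$.
\end{enumerate}
\end{Prop}

\subsection{The nested Hilbert scheme}\label{SS_nested}
Fix $n\geqslant1$. Write $\T$ for $\T_{n-1}$ and $a,b$ for the coordinates on $\C^2$. On $H_{n-1}\times\C^2$ consider the following complex in degrees $-1,0,1$:
\begin{equation}\label{eq:I}
\begin{gathered}
I:=\big[\T\xrightarrow{d^{-1}}\T\oplus\T\oplus\Str\xrightarrow{d^0}\T\big],\\
d^{-1}t=(-(b-Y)t,\,(a-X)t,\,0),\\
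d^0(t_1,t_2,f)=(a-X)t_1+(b-Y)t_2-fv.
\end{gathered}
\end{equation}
Since $v$ is cyclic, $d^0$ is surjective. So $\B:=\ker d^0$ is a vector bundle of rank $n$ with $\det\B\cong\det\T$. The inclusion of $I^\circ:=[\T\to\B]$ into $I$ is locally a homotopy equivalence.

\begin{Lem}\label{Lem:projectivization}
The scheme $H_{n,n-1}$ parameterizes, over $H_{n-1}\times\C^2$, the line bundle quotients $\phi:\B\twoheadrightarrow\Lb$ with $\phi\circ d^{-1}=0$. Locally, let $(\xi,\eta,u):\T\oplus\T\oplus\Str\to\Lb$ be any extension of $\phi$. Then $\T_n$ is $\T\oplus\Lb$, where $x,y$ act on $\Lb$ by $a,b$ and
\begin{equation}\label{eq:extension}
x\cdot t=Xt+\xi(t),\qquad y\cdot t=Yt+\eta(t),\qquad 1=v+u.
\end{equation}
\end{Lem}
\begin{proof}
For a family of nested ideals over any base, $\Lb:=\ker(\T_n\to\T)$ is a line bundle on which $x,y$ act by $a,b$. A local splitting of $\T_n\to\T$ puts $\T_n$ in the form (\ref{eq:extension}). The operators (\ref{eq:extension}) commute if and only if $(\xi,\eta,u)\circ d^{-1}=0$. Changing the splitting by $h:\T\to\Lb$ adds $h\circ d^0$ to $(\xi,\eta,u)$. So giving the triple up to a change of splitting is the same as giving its restriction $\phi$ to $\B$.

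At a given point, $v+u$ fails to be cyclic exactly when it generates a complement to $\Lb$. This means that the triple vanishes for some splitting, that is, $\phi$ vanishes at this point. Finally, the local constructions glue, since a module has no nontrivial automorphism fixing a cyclic vector.
\end{proof}

In particular, $\beta$ is projective. Hence so are $\rho\circ\alpha$ and $\alpha$. From now on $\Lb$ denotes the line bundle $\ker(\T_n\to\T_{n-1})$ on $H_{n,n-1}$, so that
\begin{equation}\label{eq:det}
\alpha^*\Str(1)\cong\beta^*\Str(1)\otimes\Lb.
\end{equation}

\begin{Lem}\label{Lem:nested}
The following claims hold.
\begin{enumerate}
\item The relative dualizing complexes of $\alpha$ and $\beta$ are isomorphic to $\Lb^{-1}$.
\item For $k\geqslant0$, $\phi$ induces a quasi-isomorphism $\Sym^kI^\circ\to\beta_*\Lb^k$. In particular, $\beta_*\Str=\Str$. Also $\beta_*\Lb^{-1}\cong\Str$.
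\item $R\Gamma(H_{n,n-1},\F)\in D^{\leqslant n-1}$ for every coherent sheaf $\F$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma \ref{Lem:projectivization}, $H_{n,n-1}$ is the zero scheme of a section of the rank $n-1$ bundle $\T^\vee\otimes\Str_{\mathbb{P}}(1)$ on the $\mathbb{P}^{n-1}$-bundle $\mathbb{P}:=\mathbb{P}(\B)$. The section is regular because $\dim H_{n,n-1}=2n$. By adjunction, the canonical bundle of $H_{n,n-1}$ is
$$\det\B\otimes\Lb^{-n}\otimes\det\T^\vee\otimes\Lb^{n-1}\cong\Lb^{-1}.$$
The targets of $\alpha,\beta$ are smooth of dimension $2n$ with trivial canonical bundles, so (1) follows.

The Koszul resolution of $\Lb^k$ on $\mathbb{P}$ has terms $\Lambda^i\T\otimes\Str_{\mathbb{P}}(k-i)$ with $0\leqslant i\leqslant n-1$. For $k\geqslant0$ they have no higher direct images, as $k-i>-n$. Their direct images $\Lambda^i\T\otimes\Sym^{k-i}\B$ form the complex $\Sym^kI^\circ$. By (1) and Grothendieck duality, $\beta_*\Lb^{-1}\cong(\beta_*\Str)^\vee=\Str$. This proves (2).

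For (3), it suffices to show that the fibers of the projective morphism $\rho\circ\alpha$ to the affine variety $V_n/S_n$ have dimension at most $n-1$. By semicontinuity and the dilation action, we need only consider the fiber $W_n$ over $0$. Let $J\in\rho^{-1}(0)$, and let $s\geqslant1$ be the dimension of the socle of $\C[x,y]/J$. The fiber of $W_n$ over $J$ consists of the lines in the socle, so it has dimension $s-1$. Now take the complex (\ref{eq:I}) for $n+1$ at the point $(J,0)$. Its $H^{-1}$ is the socle and its Euler characteristic is $1$, so $\dim H^0=s+1$. By Lemma \ref{Lem:projectivization}, the fiber of $W_{n+1}$ over $(J,0)$ is $\mathbb{P}^s$. Stratifying $\rho^{-1}(0)$ by $s$, we get $\dim W_{n+1}=\dim W_n+1$. Since $W_1$ is a point, $\dim W_n=n-1$.
\end{proof}

\section{Tautological complexes and their differences}
In this section we construct the operation $\Delta$. The complex $\Delta G$ is obtained by evaluating $G$ on a universal version of the extension (\ref{eq:extension}), which lives over the dg algebra $\Sym I$. As we want to iterate $\Delta$, we allow dg algebras from the start.

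\subsection{Definitions}
Let $R$ be a polynomial algebra in finitely many variables. It will record the coordinates of the points that have been removed.

\begin{Def}
A {\it framed module} over $R$ is a pair $(A,T)$ of a dg $R$-algebra $A$ and a dg $A$-module $T$, equipped with $A$-linear maps $X,Y,Z:T\to T$ of degrees $0,0,-1$ and an element $v\in T$ of degree $0$, such that
$$[d,X]=[d,Y]=0,\qquad[d,Z]=XY-YX,\qquad dv=0.$$
A morphism $(A,T)\to(A_1,T_1)$ is a homomorphism of dg $R$-algebras together with an $A$-linear chain map $T\to T_1$ that respects $X,Y,Z,v$.
\end{Def}

By a {\it polynomial functor of order $\leqslant\ell$} we mean an operation on graded $A$-modules of the form
$$G(T)=\bigoplus_{i=0}^\ell\big(M_i\otimes_\C T^{\otimes_Ai}\big)_{S_i},$$
where each $M_i$ is a fixed finite dimensional graded representation of $S_i$. Orders add under tensor products.

\begin{Def}
A {\it tautological complex} over $R$ of order $\leqslant\ell$ is a polynomial functor $G$ of order $\leqslant\ell$ together with, for every framed module $(A,T)$ over $R$, a differential making $G(T)$ a dg $A$-module. We require that every morphism of framed modules induce a chain map $G(T)\to G(T_1)$.
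\end{Def}

The basic example is $G(T)=T^{\otimes\ell}$ with its usual differential. The definition implies that $G$ commutes with base change: $G(A_1\otimes_AT)=A_1\otimes_AG(T)$ as dg modules. So $G$ can be applied to quasi-coherent sheaves of framed modules. Applying it to $(\Str,\T_n)$, with $d=0$ and $Z=0$, we get a bounded complex of vector bundles $G(\T_n)$ on $H_n\times\Spec R$.

\subsection{The difference of a tautological complex}\label{SS_difference}
Let $(A,T)$ be a framed module over $R[a,b]$. Form the graded $A$-module
$$I(T):=\zeta(T)\oplus\xi(T)\oplus\eta(T)\oplus Au\oplus\gamma(T).$$
Here $u$ is a free generator of degree $0$, and $\zeta,\xi,\eta,\gamma$ are $A$-linear maps of degrees $-1,0,0,1$ that identify the other four summands with shifted copies of $T$. Define a differential on $I(T)$ by
\begin{equation}\label{eq:dI}
\begin{gathered}
{[d,\gamma]}=0,\qquad[d,\xi]=\gamma\circ(a-X),\qquad[d,\eta]=\gamma\circ(b-Y),\\
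{[d,\zeta]}=\eta\circ(a-X)-\xi\circ(b-Y)-\gamma\circ Z,\qquad du=-\gamma(v).
\end{gathered}
\end{equation}
Its square is zero. The only case that needs a computation is
$$[d,[d,\zeta]]=\gamma\circ(YX-XY)+\gamma\circ[d,Z]=0.$$
Note that $I(\T_{n-1})$ is the complex (\ref{eq:I}). Now put
$$A':=\Sym_AI(T),\qquad T':=A'\otimes_A(T\oplus Ae),$$
where $e$ is a free generator of degree $0$. Define a differential $d'$ and $A'$-linear maps $X',Y',Z'$ on $T'$ by $d'e=Z'e=0$, $X'e=ae$, $Y'e=be$ and, for $t\in T$,
\begin{align*}
d't&=dt+\gamma(t)e,& X't&=Xt+\xi(t)e,\\
Z't&=Zt+\zeta(t)e,& Y't&=Yt+\eta(t)e.
\end{align*}
Set $v':=v+ue$. Then $(A',T')$ is a framed module. Indeed, the required identities are $A'$-linear and hold on $e$, while
\begin{align*}
d'd't&=[d,\gamma](t)\,e,\\
[d',X']t&=\big([d,\xi]-\gamma\circ(a-X)\big)(t)\,e,\\
[d',Y']t&=\big([d,\eta]-\gamma\circ(b-Y)\big)(t)\,e,\\
\big([d',Z']-[X',Y']\big)t&=\big([d,\zeta]-\eta\circ(a-X)+\xi\circ(b-Y)+\gamma\circ Z\big)(t)\,e,\\
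d'v'&=(du+\gamma(v))\,e
\end{align*}
all vanish by (\ref{eq:dI}).

Give $A$ and $T$ {\it weight} $0$, give $I(T)$ weight $1$, and give $e$ weight $-1$. The corresponding action of $\C^\times$ on $(A',T')$ is by automorphisms of framed modules. Hence, for a tautological complex $G$ over $R$, the differential of $G(T')$ preserves weights. We define
$$\Delta G(T):=\text{the weight $-1$ component of }G(T').$$

\begin{Lem}\label{Lem:order}
Let $G$ have order $\leqslant\ell$. Then $\Delta G$ is a tautological complex over $R[a,b]$ of order $\leqslant\ell-1$. If $\ell=0$, then $\Delta G=0$.
\end{Lem}
\begin{proof}
Expanding in powers of $e$ gives $G(T\oplus Ae)=\bigoplus_{k=0}^\ell G_k(T)e^k$ as graded modules, where $G_k$ is a polynomial functor of order $\leqslant\ell-k$. Therefore, as a graded module,
$$\Delta G(T)=\bigoplus_{k=1}^\ell\Sym_A^{k-1}I(T)\otimes_AG_k(T)e^k.$$
The $k$th summand is a polynomial functor of order $\leqslant(k-1)+(\ell-k)=\ell-1$. Morphisms of framed modules induce chain maps because $(A',T')$ is functorial in $(A,T)$.
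\end{proof}

\begin{Ex}
If $G(T)=\Lambda^\ell T$, then $\Delta G(T)=\Lambda^{\ell-1}T$. If $G(T)=\Sym^2T$, then $\Delta G(T)$ contains $I(T)$ with quotient $T$.
\end{Ex}

\subsection{Pushforward along $\beta$}
\begin{Prop}\label{Prop:triangle}
Let $G$ be a tautological complex over $R$ and $n\geqslant1$. On $H_{n-1}\times\C^2\times\Spec R$ there is a distinguished triangle
$$\Delta G(\T_{n-1})\longrightarrow\beta_*\big(\Lb^{-1}\otimes G(\T_n)\big)\longrightarrow G(\T_{n-1})\xrightarrow{+1}.$$
\end{Prop}
\begin{proof}
Apply Section \ref{SS_difference} to $(\Str,\T)$, where $\T=\T_{n-1}$. We get $(A',T')$ with $A'=\Sym I$. We will compare $T'$ with $\T_n$ by obtaining both from one framed module over the subalgebra $A^\circ:=\Sym I^\circ$.

{\it Step 1}. Locally, choose a right inverse $\sigma$ of $d^0$, and let $\pr:=1-\sigma d^0$ be the resulting projection onto $\B$. For $t\in\T$ put $\tilde t:=t-\sigma(\gamma(t))e\in T'$. By (\ref{eq:dI}),
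\begin{equation}\label{eq:tilde}
\begin{gathered}
d'\tilde t=0,\qquad Z'\tilde t=\zeta(t)e,\qquad v'=\tilde v+\pr(u)e,\\
X'\tilde t=\widetilde{Xt}+\pr(\xi(t))e,\qquad Y'\tilde t=\widetilde{Yt}+\pr(\eta(t))e.
\end{gathered}
\end{equation}
Let $T^\circ\subset T'$ be the $A^\circ$-span of $e$ and the elements $\tilde t$. It is globally defined, because two choices of $\sigma$ differ by a map into $\B$. By (\ref{eq:tilde}), $(A^\circ,T^\circ)$ is a framed module. It is graded by weight, it is locally isomorphic to $A^\circ\otimes(\T\oplus\Str e)$, and $T'=A'\otimes_{A^\circ}T^\circ$.

On $H_{n,n-1}\times\Spec R$ consider the algebra $\mathcal{S}:=\bigoplus_{j\in\Z}\Lb^j$, placed in cohomological degree $0$, with $\Lb^j$ of weight $j$. Since $\phi\circ d^{-1}=0$, the map $\phi$ extends to a homomorphism of dg algebras $\beta^*A^\circ\to\mathcal{S}$ that preserves weights. Comparing (\ref{eq:tilde}) with (\ref{eq:extension}), we see that the weight $0$ component of $\mathcal{S}\otimes_{A^\circ}T^\circ$ is $\T_n$, with its operators and cyclic vector. The local identifications are unique, so they glue. Hence $\mathcal{S}\otimes_{A^\circ}T^\circ=\mathcal{S}\otimes\T_n$. As $G$ commutes with base change,
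\begin{equation}\label{eq:base_change}
A'\otimes_{A^\circ}G(T^\circ)=G(T'),\qquad\mathcal{S}\otimes_{A^\circ}G(T^\circ)=\mathcal{S}\otimes G(\T_n).
\end{equation}

{\it Step 2}. For $k\geqslant0$, let $F^k\subset G(T^\circ)$ be the $A^\circ$-submodule generated by the elements of weight $\leqslant-k$. It is stable under the differential. Locally, as a graded module, $G(T^\circ)=\bigoplus_iA^\circ\otimes G_i(\T)e^i$, and $F^k$ is the sum of the terms with $i\geqslant k$. So the filtration is finite, it is locally split if we forget the differential, and
$$F^k/F^{k+1}=A^\circ\otimes\E_k$$
as dg modules. Here $\E_k$ is the weight $-k$ component of $F^k/F^{k+1}$, a bounded complex of vector bundles. The morphism of framed modules $(A^\circ,T^\circ)\to(\Str,\T)$ that kills $I^\circ$ and $e$ identifies $\E_0$ with $G(\T)$.

{\it Step 3}. Transport this filtration to both modules in (\ref{eq:base_change}) and take the components of weight $-1$. We get a filtration of $\Delta G(\T)$ with quotients $\Sym^{k-1}I\otimes\E_k$, $k\geqslant1$. We also get a filtration $\N^0\supset\N^1\supset\cdots$ of $\N^0:=\Lb^{-1}\otimes G(\T_n)$ with quotients $\Lb^{k-1}\otimes\beta^*\E_k$, $k\geqslant0$.

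The weight $-1$ component $G(T^\circ)_{-1}$ lies in $F^1$, so there are maps of filtered complexes
$$\Delta G(\T)\longleftarrow G(T^\circ)_{-1}\longrightarrow\beta_*\N^1.$$
On the $k$th quotients, $k\geqslant1$, they are the natural maps
$$\Sym^{k-1}I\otimes\E_k\longleftarrow\Sym^{k-1}I^\circ\otimes\E_k\longrightarrow\beta_*\Lb^{k-1}\otimes\E_k.$$
The left one is a quasi-isomorphism because $I^\circ\to I$ is locally a homotopy equivalence and we are in characteristic $0$. The right one is a quasi-isomorphism by Lemma \ref{Lem:nested}(2). Hence $\beta_*\N^1\cong\Delta G(\T)$. By the same lemma,
$$\beta_*(\N^0/\N^1)=\beta_*\Lb^{-1}\otimes\E_0\cong G(\T).$$
It remains to apply $\beta_*$ to $0\to\N^1\to\N^0\to\N^0/\N^1\to0$.
\end{proof}

\section{The vanishing theorem}
In this section we prove (\ref{eq:vanishing}) and deduce that the complexes $\Pro_n$ defined by (\ref{eq:def_P}) are globally generated vector bundles.

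\subsection{First properties of $\Pro_n$}
The algebra $\C[V_n]=\C[V_{n-1}][x_n,y_n]$ acts on $\Pro_n$: the subalgebra $\C[V_{n-1}]$ acts through $\Pro_{n-1}$, and $x_n,y_n$ act on $\Str_{\C^2}$ as $a,b$. Pulling back $1\in\Pro_0$ repeatedly gives a section $1\in H^0(H_n,\Pro_n)$.

\begin{Lem}\label{Lem:P_basic}
The complex $R\Gamma(\Pro_n)$ is the free $\C[V_n]$-module on $1$, placed in degree $0$. There is a $\C[V_n]$-linear isomorphism $\Pro_n^\vee\cong\Pro_n(-1)$.
\end{Lem}
\begin{proof}
We induct on $n$. Since $\beta_*\Str=\Str$, we have $R\Gamma(\Pro_n)=R\Gamma(\Pro_{n-1})\otimes\C[x_n,y_n]$. Grothendieck duality and Lemma \ref{Lem:nested}(1), followed by the inductive assumption and (\ref{eq:det}), give
$$\Pro_n^\vee\cong\alpha_*\big(\beta^*\Pro_{n-1}^\vee\otimes\Lb^{-1}\big)\cong\alpha_*\big(\beta^*\Pro_{n-1}\otimes\alpha^*\Str(-1)\big)\cong\Pro_n(-1).$$
Duality and the projection formula are functorial, so they respect the action of $\C[V_n]$.
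\end{proof}

\subsection{Reduction to small $n$}
For a tautological complex $G$ over $R$, set
$$C_n(G):=R\Gamma\big(H_n\times\Spec R,\ \Pro_n\otimes G(\T_n)^\vee\big).$$

\begin{Prop}\label{Prop:reduction}
Let $G$ have order $\leqslant\ell$, and let $m\in\Z$. If $C_n(G)\in D^{\leqslant m}$ for $0\leqslant n\leqslant\ell$, then $C_n(G)\in D^{\leqslant m}$ for all $n$.
\end{Prop}
\begin{proof}
Dualize the triangle of Proposition \ref{Prop:triangle}. By Lemma \ref{Lem:nested}(1), the middle term becomes $\beta_*(G(\T_n)^\vee)$. Now tensor with $\Pro_{n-1}$ and apply $R\Gamma$. By the projection formulas for $\alpha$ and $\beta$, we get a triangle
\begin{equation}\label{eq:difference}
C_{n-1}(G)\otimes\C[a,b]\longrightarrow C_n(G)\longrightarrow C_{n-1}(\Delta G)\xrightarrow{+1}.
\end{equation}

We induct on $\ell$, for all $R$ at once. For $1\leqslant n\leqslant\ell$ the first two terms of (\ref{eq:difference}) lie in $D^{\leqslant m}$, hence so does the third. Thus $C_k(\Delta G)\in D^{\leqslant m}$ for $k\leqslant\ell-1$. By Lemma \ref{Lem:order} and the inductive assumption, this holds for all $k$. (When $\ell=0$ it holds because $\Delta G=0$.) Now (\ref{eq:difference}) and induction on $n$ show that $C_n(G)\in D^{\leqslant m}$ for all $n$.
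\end{proof}

\subsection{Local freeness and global generation}
\begin{Thm}\label{Thm:bundle}
For every $n$, the vanishing (\ref{eq:vanishing}) holds, and $\Pro_n$ is a vector bundle generated by its global sections.
\end{Thm}
\begin{proof}
The case $n=0$ is trivial. Let $n\geqslant1$ and suppose that $\Pro_0,\ldots,\Pro_{n-1}$ are vector bundles.

{\it Step 1}. Let $G(T)=T^{\otimes\ell}$ with $\ell\geqslant1$ and $R=\C$. Then $C_0(G)=0$. For $1\leqslant k\leqslant n$, the complex $C_k(G)$ computes the cohomology of the vector bundle $\beta^*\Pro_{k-1}\otimes(\T_k^\vee)^{\otimes\ell}$ on $H_{k,k-1}$. So $C_k(G)\in D^{\leqslant k-1}$ by Lemma \ref{Lem:nested}(3). It follows that $C_n(G)\in D^{\leqslant\ell-1}$: directly if $n\leqslant\ell$, and by Proposition \ref{Prop:reduction} if $n>\ell$. This is (\ref{eq:vanishing}).

{\it Step 2}. Fix $J\in H_n$. Generators $f_1,\ldots,f_r$ of the ideal $J$ define a section of $\T_n^{\oplus r}$. Its zero scheme parameterizes families of codimension $n$ ideals that contain $J$, so it is the reduced point $J$. Let $K$ be the Koszul complex of this section. Then $K^0=\Str$ is a subcomplex, and $K^{-\ell}=\Lambda^\ell\big((\T_n^\vee)^{\oplus r}\big)$ is a direct summand of a sum of copies of $(\T_n^\vee)^{\otimes\ell}$. By Step 1,
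$$R\Gamma\big(\Pro_n\otimes(K/K^0)\big)\in D^{\leqslant-1}.$$
Together with Lemma \ref{Lem:P_basic}, this shows that $R\Gamma(\Pro_n\otimes K)\in D^{\leqslant0}$ and that
\begin{equation}\label{eq:surjection}
H^0(H_n,\Pro_n)\longrightarrow H^0(H_n,\Pro_n\otimes K)\quad\text{is surjective.}
\end{equation}

{\it Step 3}. The cohomology sheaves of $\Pro_n\otimes K$ are supported at $J$, so their stalks are the groups $H^j(H_n,\Pro_n\otimes K)$. Suppose that $m$ is the largest integer with $\mathcal{H}^m(\Pro_n)_J\neq0$. Then $\mathcal{H}^m(\Pro_n\otimes K)$ is the fiber of $\mathcal{H}^m(\Pro_n)$ at $J$, which is nonzero by Nakayama's lemma. So $m\leqslant0$ by Step 2. On the other hand, $\Pro_n$ is the derived pushforward of a sheaf, so it has no cohomology in negative degrees. As $J$ was arbitrary, $\Pro_n$ is a sheaf.

The target of (\ref{eq:surjection}) is now the fiber of $\Pro_n$ at $J$, so $\Pro_n$ is globally generated. Finally, $\Pro_n^\vee\cong\Pro_n(-1)$ is also a sheaf, that is, $\mathcal{E}xt^i(\Pro_n,\Str)=0$ for $i>0$. Since $H_n$ is smooth, $\Pro_n$ is locally free.
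\end{proof}

\section{Proofs of the main results}
It remains to identify $\Pro_n$, first with $\pi_*\Str_{IH_n}$ and then with $\Pro_n^{BK}$.

\subsection{The isospectral Hilbert scheme}
\begin{Prop}\label{Prop:isospectral}
There is a $\C[V_n]$-linear isomorphism $\pi_*\Str_{IH_n}\cong\Pro_n$ that sends $1$ to $1$. Moreover, (\ref{eq:Haiman}) holds.
\end{Prop}
\begin{proof}
We induct on $n$, the case $n=0$ being trivial. By the inductive assumption and Theorem \ref{Thm:bundle}, $IH_{n-1}$ is flat over $H_{n-1}$. So $IH_{n,n-1}$ is finite, flat and generically \'etale over the variety $H_{n,n-1}$, and hence is reduced. Its natural morphism to $H_n\times V_n$ therefore factors through a morphism $\hat\alpha$ to $IH_n$. This morphism is surjective, because $\C[x,y]/J$ has a one-dimensional submodule at every point of its support.

The direct image of $\Str_{IH_{n,n-1}}$ on $H_{n,n-1}$ is $\beta^*\Pro_{n-1}$, so $\Pro_n=\pi_*\hat\alpha_*\Str_{IH_{n,n-1}}$. Pullback of functions gives a $\C[V_n]$-linear map
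\begin{equation}\label{eq:pullback}
\pi_*\Str_{IH_n}\longrightarrow\pi_*\hat\alpha_*\Str_{IH_{n,n-1}}=\Pro_n
\end{equation}
that sends $1$ to $1$. It is injective because $\hat\alpha$ is surjective and $IH_n$ is reduced. Its image contains all global sections of $\Pro_n$ by Lemma \ref{Lem:P_basic}, so it is surjective by Theorem \ref{Thm:bundle}. Since $\pi$ is finite, (\ref{eq:Haiman}) follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:Haiman} and \ref{Thm:normalization}]
The scheme $IH_n$ is finite and flat over the smooth variety $H_n$, so it is Cohen--Macaulay. The direct image of its dualizing sheaf is $\Pro_n^\vee$. The isomorphism $\Pro_n^\vee\cong\Pro_n(-1)$ is linear over $\Str\otimes\C[V_n]$, hence over its quotient $\pi_*\Str_{IH_n}$. So the dualizing sheaf is the line bundle $\pi^*\Str(-1)$, and $IH_n$ is Gorenstein.

By Proposition \ref{Prop:classical}(3),(4), the singular locus of $IH_n$ lies over a proper closed subset of $E$, so it has codimension at least $2$. By Serre's criterion $IH_n$ is normal. In particular, its normalization morphism is an isomorphism.
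\end{proof}

\subsection{The Bezrukavnikov--Kaledin bundle}
Proposition \ref{Prop:isospectral} equips $\Pro_n$ with an action of $\C[V_n]\#S_n$. Note that $\Pro_n^{S_{n-1}}\cong\T_n$. Indeed, $f\mapsto f(x_n,y_n)$ defines a map $\T_n\to\Pro_n^{S_{n-1}}$ of vector bundles of rank $n$. It is surjective because $\C[V_n]^{S_{n-1}}$ is generated by $x_n,y_n$ and the power sums $\sum_{i=1}^nx_i^py_i^q$.

The next proposition recovers the classification from \cite{L_Procesi} in our setting. The computation of $\Gamma(\Q)$ is taken from that paper, and Step 2 is an argument familiar from the McKay correspondence for surfaces, compare \cite{AV}.

\begin{Prop}\label{Prop:classification}
Every normalized Procesi bundle $\Q$ is $\C[V_n]\#S_n$-linearly isomorphic to $\Pro_n$ or to $\Pro_n^\vee$. If $\Q^{S_{n-1}}\cong\T_n$, then it is isomorphic to $\Pro_n$.
\end{Prop}
\begin{proof}
For $n\leqslant1$ we have $\Q=\Str=\Pro_n$, so let $n\geqslant2$.

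{\it Step 1}. Let $\epsilon\in\C S_n$ be the averaging idempotent. Then
$$\Gamma(\Q)=\Hom(\epsilon\Q,\Q)=(\C[V_n]\#S_n)\epsilon=\C[V_n].$$
So $\Str\otimes_{\C[V_n]^{S_n}}\C[V_n]$ has evaluation maps to both $\Pro_n$ and $\Q$. They are isomorphisms outside $E$, because $\rho$ is an isomorphism there. The first map is surjective, and its kernel is torsion and so is killed by the second. We get a $\C[V_n]\#S_n$-linear map $\Pro_n\to\Q$ that is an isomorphism outside $E$. Since $E$ is irreducible, its determinant vanishes either on all of $E$ or nowhere. So this map is an isomorphism provided $\Q$ is globally generated at one point of $E$.

{\it Step 2}. Let $z$ be as in Proposition \ref{Prop:classical}(4), with maximal ideal $\mathfrak{m}$ and fiber $\Sigma:=\rho^{-1}(z)\cong\mathbb{P}^1$. Let $\F$ be a vector bundle on $H_n$ with $H^1(H_n,\F)=0$. Near $z$ the fibers of $\rho$ have dimension at most $1$, so $R^1\rho_*$ is right exact there. Hence near $z$ it vanishes on $\F/\mathfrak{m}\F$ and on $\mathfrak{m}\F$, both of which are quotients of sums of copies of $\F$. Therefore
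\begin{equation}\label{eq:restriction}
H^1(\Sigma,\F|_\Sigma)=0,\qquad\Gamma(\F)\to\Gamma(\F|_\Sigma)\text{ is surjective.}
\end{equation}
This applies to $\mathcal{E}nd(\Q)$ and to its direct summand $\Q$.

{\it Step 3}. Write $\Q|_\Sigma=\bigoplus_i\Str_{\mathbb{P}^1}(d_i)$. By (\ref{eq:restriction}) for $\mathcal{E}nd(\Q)$, any two of the $d_i$ differ by at most $1$. One of them is $0$, as $\Str$ is a direct summand of $\Q$. So either all $d_i\geqslant0$ or all $d_i\leqslant0$. In the first case (\ref{eq:restriction}) shows that $\Q$ is globally generated along $\Sigma$, and $\Q\cong\Pro_n$ by Step 1. In the second case the same argument gives $\Q^\vee\cong\Pro_n$. If $\T_n$ is a direct summand of $\Q$, then some $d_i$ is positive because $\det\T_n$ is ample, so we are in the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:inductive}]
The morphism $\hat\alpha$ is $S_{n-1}$-equivariant. So (\ref{eq:pullback}) is a $\C[V_n]\#S_{n-1}$-linear isomorphism
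$$\pi_*\Str_{IH_n}\xrightarrow{\sim}\alpha_*\beta^*\big(\pi_*\Str_{IH_{n-1}}\boxtimes\Str_{\C^2}\big).$$
By Propositions \ref{Prop:isospectral} and \ref{Prop:classification}, there is a $\C[V_k]\#S_k$-linear isomorphism $\pi_*\Str_{IH_k}\cong\Pro_k^{BK}$ for every $k$. Taking $k=n-1$ and $k=n$ finishes the proof.
\end{proof}

\end{document}
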